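\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{remark*}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\id}{\operatorname{id}}

\begin{document}
\title{Duality and the closing lemma for piecewise smooth $CAT(0)$ complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a geodesically complete $CAT(0)$ complex of any finite dimension whose simplices carry smooth Riemannian metrics. We show that a discrete group acting on $X$ cocompactly, or with finite covolume, satisfies the duality condition of Chen and Eberlein. This gives the closing lemma conjectured by Ballmann and Buyalo for such actions: either the group contains a rank one isometry, or every geodesic of $X$ lies in a flat plane.

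In the cocompact case the alternative is a quasi-isometry invariant, and the first case forces the intersection graph of top dimensional flats to have infinite diameter.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Summary of results}
A \textit{line} in a $CAT(0)$ space $X$ is a complete unit speed geodesic. It has \textit{rank one} if it bounds no flat half-plane, and an isometry has rank one if it has such an axis.

The rank rigidity conjecture \cite{BaBu} has two halves. The first is a \textit{closing lemma}: if $X$ contains a rank one line, then a sufficiently large group of isometries should contain a rank one element. The second says that a geodesically complete space with such a group and no rank one line should be a product, a symmetric space or a Euclidean building. For manifolds both halves rest on the following form of recurrence \cite{CE,Ba}.

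\begin{definition}
Two points $\xi,\eta\in\partial X$ are \textit{dual} for a group $\Gamma$ of isometries if there are $\gamma_j\in\Gamma$ with $\gamma_jx\to\xi$ and $\gamma_j^{-1}x\to\eta$. The group satisfies the \textit{duality condition} if the two endpoints of every line are dual.
\end{definition}

For Riemannian manifolds of finite volume, duality comes from Poincar\'e recurrence for the Liouville measure. Ballmann and Brin \cite{BB95} constructed a Liouville measure on piecewise smooth complexes, but it only sees geodesics which avoid the skeleton of codimension two. In general an open set of geodesics passes through that skeleton. For geometric actions on singular spaces, the closing lemma has been obtained by other means in several cases:
\begin{itemize}
\item Piecewise smooth complexes of dimension $2$: \cite{BB95}.
\item Piecewise Euclidean complexes of dimension $3$: \cite{BB00}.
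\item Cube complexes: \cite{CS}.
\item Spaces without $3$--flats: \cite{St3}; see also \cite{Ri}.
\end{itemize}

We prove duality in the setting of \cite{BB95}, in every dimension. A \textit{piecewise smooth complex} is a locally finite simplicial complex of finite dimension with a Riemannian metric on each closed simplex. The metrics are smooth up to the boundary and agree on common faces, and the complex carries the induced length metric. Faces need not be totally geodesic, maximal simplices may have different dimensions, and links may be disconnected.

For a simplex $\sigma$, let $\deg\sigma$ be the number of isolated points of its link plus twice the number of the other components. Put
\begin{equation}\label{weight}
\varphi(\sigma)=\deg\sigma\,(\deg\sigma-2).
\end{equation}
In a geodesically complete complex no link is a single point. So $\varphi\ge 0$, and $\varphi(\sigma)>0$ exactly when the link is disconnected and is not a pair of points.

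Let $\Gamma$ act properly discontinuously by simplicial isometries. We write $\sum'$ for a sum over representatives of the $\Gamma$--orbits of simplices, in which the term of $\sigma$ is divided by the order of its stabilizer. We say that $\Gamma$ has \textit{finite covolume} if
\begin{equation}\label{covol}
{\sum_{\sigma\text{ maximal}}}'\vol(\sigma)+{\sum_{\dim\sigma\ge1}}'\varphi(\sigma)\vol(\sigma)<\infty ,
\end{equation}
where each simplex is measured in its own dimension. Cocompact actions have finite covolume. For a manifold, \eqref{covol} is the usual condition.

\begin{thm}\label{main}
Let $X$ be a geodesically complete piecewise smooth $CAT(0)$ complex, and let $\Gamma$ act on $X$ with finite covolume. Then $\Gamma$ satisfies the duality condition.
\end{thm}

In the rest of the paper $X$ and $\Gamma$ are as in Theorem \ref{main}, and $X$ is not a point. Combining the theorem with results of Ballmann \cite{Ba} and Ontaneda--Ricks \cite{OR}, we obtain the closing lemma.

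\begin{thm}\label{closing}
The endpoints of any rank one line in $X$ are limits of the endpoints of axes of rank one elements of $\Gamma$. Moreover, exactly one of the following holds:
\begin{enumerate}
\item $\Gamma$ contains a rank one isometry.
\item Every line in $X$ lies in a flat plane.
\end{enumerate}
\end{thm}

Huang \cite{Hu} studied the graph $\mathcal G_1$ whose vertices are the top dimensional flats, two of them being adjacent if their coarse intersection contains a line. For right-angled Artin groups he showed that its diameter detects product decompositions. He asked whether the intersection pattern of these flats detects products among all cocompact geodesically complete $CAT(0)$ spaces. The next result shows that, for our complexes, a finite diameter at least forces higher rank.

\begin{cor}\label{flats}
Suppose that $\Gamma$ acts cocompactly.
\begin{enumerate}
\item If $X$ contains a flat plane and $\mathcal G_1$ has finite diameter, then every line in $X$ lies in a flat plane.
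\item If $X'$ is another such complex with a cocompact action and is quasi-isometric to $X$, then the same case of Theorem \ref{closing} holds for both.
\end{enumerate}
\end{cor}

Theorem \ref{main} will be deduced from a conservation law. Below, $\angle$ denotes the Tits angle, and $\partial X$ carries the cone topology.

\begin{thm}\label{law}
For every nonempty closed $\Gamma$--invariant set $B\subset\partial X$ and every line $c$,
\[
\min_{\xi\in B}\angle(\xi,c(-\infty))+\sup_{\xi\in B}\angle(\xi,c(+\infty))=\pi .
\]
\end{thm}

A subset of a $CAT(1)$ space is \textit{symmetric} if it contains all antipodes of each of its points. Such subsets are the input for the rigidity theorems of Lytchak \cite{Ly} and the starting point of Stadler's argument in \cite{St2}.

\begin{cor}\label{rigid}
Suppose that $X$ is not a line and that $\Gamma$ does not act minimally on $\partial X$. Then $\partial X$ has a nonempty proper closed symmetric subset. If the Tits boundary is geodesically complete, then $X$ is a nontrivial product, or a symmetric space or Euclidean building of higher rank.
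\end{cor}

\begin{remark*}
These results fall short of the full conjecture in two ways. We do not prove that every complex in case (2) of Theorem \ref{closing} is rigid, so Huang's question is only partly answered. Also, our proof uses the smooth strata and does not cover arbitrary geodesically complete $CAT(0)$ spaces.
\end{remark*}

\subsection{Sketch of proofs}
Fix $B$ as in Theorem \ref{law}. Along a geodesic, consider the largest slope of a Busemann function centered in $B$. By convexity it is nondecreasing, and Theorem \ref{law} says that it is constant.

\textit{Step 1:} On a maximal simplex, invariance of the Liouville measure shows that the slope is constant along geodesics. A Jacobi field argument then shows that it is invariant under all parallel transport.

\textit{Step 2:} The slope might still jump when a geodesic crosses a face, and no local argument excludes this. It happens in the cone over the incidence graph of a finite affine plane, with edges of length $\pi/3$ and with $B$ the set of points. We show that the normal cone of a face of largest dimension at which a jump occurs must resemble this example. Its link is essentially a bipartite graph, and the branching on one side is heavier than on the other. A similar parity issue appears in \cite{Ri}.

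\textit{Step 3:} On each simplex with $\varphi>0$, the Steiner point of the slope function is a parallel vector field. We apply the divergence theorem to these fields with the weights $\varphi$. By Step 2 all boundary terms have the same sign, and jumps contribute strictly. So there are no jumps.

\textit{Step 4:} A geodesic may also run along a curved face, possibly for a Cantor set of times. There the derivative of the slope is the pairing of the second fundamental form with a subgradient of the slope function. Minimality of the geodesic makes this pairing nonpositive.

\subsection{Organization of the paper}
Section \ref{prelim} collects background and introduces the slope function. Section \ref{cones} carries out Step 2, which is a statement about polyhedral cones. Steps 1 and 3 are in Section \ref{jumps}, and Step 4 is in Section \ref{tangent}. The results above are deduced in Section \ref{applications}.

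\section{Preliminaries}\label{prelim}
\subsection{$CAT(\kappa)$ spaces}
We refer to \cite{BH,KL} for $CAT(\kappa)$ spaces and spherical buildings. $CAT(0)$ spaces are assumed to be complete, so $X$ is proper. Two points of a $CAT(1)$ space are \textit{antipodal} if their distance is at least $\pi$. In a Euclidean cone we write $\langle u,v\rangle=|u||v|\cos\angle(u,v)$. Two vectors are \textit{opposite} if they have the same length and make the angle $\pi$, or are both zero.

For a geodesic $c$, let $c^+(t)$ and $c^-(t)$ be the unit vectors of $T_{c(t)}X$ pointing forward and backward along $c$. The Busemann function $b_\xi$ is convex, and its derivative along $u\in T_xX$ is $-\langle u,\log_x\xi\rangle$. Its slope along a ray to $\eta$ tends to $-\cos\angle(\xi,\eta)$. The tangent cones and spaces of directions of $X$ are geodesically complete, and every direction is tangent to a geodesic \cite[Section 5]{LN}.

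\begin{thm}[{\cite[Main Theorem]{Ly}}]\label{lytchak}
A finite dimensional geodesically complete $CAT(1)$ space with a nonempty proper closed symmetric subset is a spherical join or a spherical building.
\end{thm}

We also use two structure results. First, a finite dimensional $CAT(0)$ space is uniquely a product of a Euclidean space and irreducible factors \cite{FL}. Second, an infinite irreducible closed subgroup of $O(n)$ which is topologically generated by reflections equals $O(n)$ \cite{EP}.

\subsection{Piecewise smooth complexes}
Let $x$ lie in the open simplex $\tau$. Freezing the metrics of the simplices at $x$ gives a piecewise Euclidean cone. Barycentric coordinates identify small neighbourhoods of $x$ with neighbourhoods of its apex, with bi-Lipschitz constants tending to $1$. So this cone is the tangent cone, and
\[
T_xX=T_x\tau\times N_x .
\]
The \textit{normal cone} $N_x$ is the cone over a piecewise spherical complex $\Sigma_x$ with the combinatorics of $\Lk\tau$. The vectors $c^\pm(t)$ are the one-sided derivatives of $c$ in these coordinates. See \cite{BB95}.

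An open maximal simplex is an open subset of $X$, so its Riemannian geodesics are geodesics of $X$. On it, $\nabla b_\xi(x)=-\log_x\xi$ is continuous in $(x,\xi)$.

\subsection{The slope function}
Fix a nonempty closed $\Gamma$--invariant set $B\subset\partial X$. For $u\in T_xX$ put
\[
s^+(u)=\max_{\xi\in B}\bigl(-\langle u,\log_x\xi\rangle\bigr),\qquad s^-(u)=\max_{\xi\in B}\langle u,\log_x\xi\rangle .
\]
These functions are $\Gamma$--invariant, and they are $1$--Lipschitz on each tangent cone. The \textit{slope} of a geodesic $c$ is $S_c(t)=s^+(c^+(t))$.

\begin{lem}\label{monotone}
The function $S_c$ is nondecreasing and right continuous, and its left limit at $t$ is $s^-(c^-(t))$. In particular, $s^+(v)\ge s^-(w)$ for opposite vectors $v,w$. If $c$ is a line, then
\[
S_c(-\infty)=\max_{\xi\in B}\cos\angle(\xi,c(-\infty)),\qquad S_c(+\infty)=\sup_{\xi\in B}\bigl(-\cos\angle(\xi,c(+\infty))\bigr).
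\]
\end{lem}

\begin{proof}
The numbers $s^+(c^+(t))$ and $s^-(c^-(t))$ are the maxima over $B$ of the right and left derivatives of the convex functions $b_\xi\circ c$. These derivatives are monotone in $t$ and continuous in $\xi$. Increasing limits commute with the supremum over $B$, and so do decreasing limits, since $B$ is compact. Finally, two opposite unit vectors are $c^+(0)$ and $c^-(0)$ for some geodesic $c$.
\end{proof}

A point $x\in X$ is \textit{good} if $s^+(v)=s^-(w)$ for all opposite $v,w\in T_xX$. On an open maximal simplex we have $s^+(u)=s^-(-u)$, so its points are good. There we write $s=s^+$. It is a continuous function on the tangent bundle and is convex on each fibre.

\section{Labelled cones}\label{cones}
\subsection{Definitions}
In this section $N$ is the Euclidean cone, with apex $o$, over a finite piecewise spherical complex $\Sigma$ which is $CAT(1)$ and geodesically complete. We view $\Sigma$ as the set of unit vectors of $N$. The linear span of a cell $\rho$ of $N$ is denoted by $E_\rho$.

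\begin{definition}
Let $P$ be a Euclidean space. A \textit{labelling} of $N$ is a family of continuous functions $f_\rho\colon E_\rho\times P\to\R$ which agree on the spans of common faces and satisfy $|f_\rho(y,p)|\le|y|+|p|$. For $y\in\rho$ put $f^\pm(y)=f_\rho(\pm y)$.

Each tangent cone $T_yN$ is labelled by the same functions $f_\rho$. The point $y$ is \textit{good} if $f^+(v)=f^-(w)$ for all opposite $v,w\in T_yN$.
\end{definition}

As in this definition, we suppress the parameter $p$. Equalities, inequalities and symmetries of labels are required to hold for every $p\in P$.

A geodesic of $N$ crosses finitely many cells. If all its points are good, then the label of its velocity is the same in all of them. This has two consequences.

\begin{lem}\label{transport}
\begin{enumerate}
\item Suppose that a ray starts in the interior of $\rho$ with velocity $e\in E_\rho$ and consists of good points. Let $y\in N$ be its asymptotic direction, with $|y|=|e|$. Then $f_\rho(e)=f^+(y)$.
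\item Let $\gamma$ be a local geodesic of $\Sigma$ consisting of good points. Then there is a function $F$ on $\R^2=\mathbb C$ with $f^\pm(r\gamma(t))=F(\pm re^{it})$ for $r\ge0$. In particular, $f^+(r\gamma(\pi))=f^-(r\gamma(0))$.
\end{enumerate}
\end{lem}

\begin{proof}
The ray in (1) eventually moves with velocity $y$ in a cell containing $y$. For (2), develop the cone over $\gamma$ into the plane. Each cell it meets gives a function on $\R^2$. Consecutive functions agree on vectors transverse to the separating ray, hence everywhere.
\end{proof}

Let $f$ be a label on a Euclidean space $E$. Consider the closed group generated by the reflections preserving $f$. By \cite{EP}, there is an orthogonal decomposition $E=E_0\oplus U_1\oplus\dots\oplus U_m$, with $\dim U_i\ge2$, such that this group is the product of a finite group acting on $E_0$ and the groups $O(U_i)$.

We call the $U_i$ the \textit{radial subspaces} of $f$. They are the maximal subspaces $U$ of dimension at least two for which $O(U)$ preserves $f$. The normal vector of a reflection preserving $f$ lies in $E_0$ or in one $U_i$.

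Restricting $f$ to the sum of $E_0$ and one line in each $U_i$ gives the \textit{reduction} of $f$. It is a function on $E_0\times\R^m$, well defined up to isometry. Put $\rk f=\dim E_0+m$.

\begin{lem}\label{unfold}
Let $F$ be a label on $A\times\R$ which is even in the last variable. Put $f(a,e)=F(a,|e|)$ on $A\times E$, where $\dim E\ge2$. The radial subspaces of $f$ are those of $F$, with the last axis replaced by $E$, together with $E$ itself if that axis lies in no radial subspace of $F$. In particular, $f$ and $F$ have isometric reductions.
\end{lem}

\begin{proof}
A radial subspace of $F$ contains the last axis or lies in $A$, and $f$ is rotation invariant on the corresponding subspace of $A\times E$. Conversely, $E$ lies in a radial subspace of $f$, the other radial subspaces lie in $A$, and $F$ is rotation invariant on the corresponding subspaces of $A\times\R$. The lemma follows by maximality.
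\end{proof}

\subsection{Good cones}
\begin{lem}\label{goodcone}
Let $T$ be a labelled cone all of whose points are good. There is a canonical splitting $T=T_0\times U_1\times\dots\times U_m$, where $T_0$ is a point or the cone over a spherical building and $\dim U_i\ge2$, with the following properties. We call the $U_i$ the \textup{radial factors}.
\begin{enumerate}
\item The labels of all maximal cells have the same reduction $F$, up to isometry. It is defined on the product of an apartment of $T_0$ with $\R^m$. It is invariant under the Weyl group of the thick factors of $T_0$, and it is even in each of the last $m$ variables. Moreover, $f^+$ is obtained by applying $F$ to the type of the $T_0$--component and the lengths of the other components.
\item For $z\in T$, the radial factors of $T_zT$ are those of the cones $T_{z_i}U_i$ which have dimension at least two.
\item Suppose that $T$ is the product of $\R^j$ with the cone over a disconnected complex which is not a pair of points. Then each label $f_\rho$ is invariant under the orthogonal maps fixing $\R^j$, and $\rk F\le j+1$.
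\end{enumerate}
\end{lem}

\begin{proof}
Write $T=C\times Y_1\times\dots\times Y_l$. Here $C$ is the product of the Euclidean factor and the cones over thick irreducible buildings, and the $Y_j$ are the remaining irreducible factors.

Let $\Lambda$ be the link of a non-Euclidean irreducible factor. Fix opposite vectors $x,x'$ in the complementary factor and $r>0$. For $v\in\Lambda$ put $h(v)=f^+(x,rv)$ and $h'(v)=f^-(x',rv)$. Since the apex is good,
\[
h(v)=h'(w)\qquad\text{whenever $v,w\in\Lambda$ are antipodal.}
\]
So $h$ agrees at any two points with a common antipode. There are three possibilities.
\begin{itemize}
\item If $\Lambda$ is a thick building, then any two points of the same type have a common antipode. So $h$ depends only on the type.
\item If $\Lambda$ is connected and not a building, note that the unordered pair $\{h,h'\}$ takes the same value at antipodal points. Its level sets are closed and symmetric, so it is constant by Theorem \ref{lytchak}. Hence $h$ is constant.
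\item If $\Lambda$ is disconnected, then $h$ is again constant. This is clear if there are at least three components. If there are two, then $h$ is constant on each. One of them has positive dimension and contains an antipodal pair $v,v'$, and $h(v)=h'(v')=h(w)$ for $w$ in the other.
\end{itemize}

Let $A$ be an apartment of $C$. We have shown that $f^+$ is given by a function $\hat F$ on $A\times\R^l$ which is invariant under the Weyl group and even in the last $l$ variables. At an interior point of a maximal cell $\rho$ all factors have Euclidean tangent cones, so $E_\rho=A\times E_1\times\dots\times E_l$. By Lemma \ref{transport}(1),
\[
f_\rho(a,e_1,\dots,e_l)=\hat F(a,|e_1|,\dots,|e_l|).
\]
By Lemma \ref{unfold}, the reduction of $f_\rho$ is the reduction $F$ of $\hat F$. This formula also proves (3).

Each irreducible component of the Weyl group, and each of the last $l$ axes, lies in a given radial subspace of $\hat F$ or is orthogonal to it. So each radial subspace of $\hat F$ corresponds to a factor of $T$. Let the $U_i$ be these factors, together with the $Y_j$ contained in none of them. Then (1) holds.

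Finally, the function $\hat F$ for $T_zT$ arises from the one for $T$ by replacing some of the last $l$ variables by Euclidean norms. So (2) follows from Lemma \ref{unfold}.
\end{proof}

\subsection{The flux inequality}
For $v\in\Sigma$, define $\deg v$ and $\varphi(v)$ as in \eqref{weight}, using the link of $v$ in $\Sigma$. Then $\varphi(v)=0$ unless $v$ is a vertex. The \textit{flux} at $v$ is
\[
J(v)=\int_P\int_0^\infty r\,\bigl(f^+(rv,p)-f^-(rv,p)\bigr)\,e^{-r^2-|p|^2}\,dr\,dp .
\]

\begin{prop}\label{flux}
Suppose that $\Sigma$ is connected, that all points of $N\setminus\{o\}$ are good, and that
\begin{equation}\label{ineq}
f^+(v)\ge f^-(w)\qquad\text{for all opposite }v,w\in N .
\end{equation}
Then $\sum_v\varphi(v)J(v)\le0$. If equality holds, then $o$ is good.
\end{prop}

\begin{proof}
Lemma \ref{goodcone} applies to $T_yN$ for $y\ne o$. Since $\Sigma$ is connected, the labels of all maximal cells of $N$ have the same reduction $F$. Let $D$ be the group of orthogonal maps preserving $F$. By Lemma \ref{transport}(2), $o$ is good whenever the length metric of $\Sigma$ has diameter at most $\pi$.

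\medskip\noindent\textit{Case 1: $-\id\in D$.} This includes the case $\rk F=1$, since the maximal cells have dimension at least two. Here $f^+=f^-$, so $J=0$. Applying \eqref{ineq} in both orders shows that $o$ is good.

\medskip\noindent\textit{Case 2: $\rk F\ge3$.} By Lemma \ref{goodcone}(3), $\varphi$ vanishes on $\Sigma$. We show that $\Sigma$ has diameter at most $\pi$, by the second variation argument of Bonnet and Myers.

Suppose that $\gamma\colon[0,L]\to\Sigma$ is a shortest path with $L>\pi$. After moving $\gamma(0)$ slightly, we may assume that it is interior to a maximal cell and has a nonzero component in each radial subspace of that cell. Let $\Pi_t\subset T_{\gamma(t)}N$ be the tangent plane of the cone over $\gamma$. Its projection to any factor is a flat. Call a vector of $T_{\gamma(t)}N$ \textit{horizontal} if its component in each radial factor lies in the projection of $\Pi_t$.

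At $t=0$ the horizontal vectors form a linear space of dimension at least $\rk F\ge3$ containing $\Pi_0$. So an initial part of $\gamma$ is the edge $\theta=0$ of a spherical band, with metric $\cos^2\theta\,dt^2+d\theta^2$ for $0\le\theta\le\epsilon$, whose tangent vectors along $\gamma$ are horizontal. We claim that, after decreasing $\epsilon$, the band continues along all of $\gamma$.

While $\gamma$ stays in one open simplex, the labelled tangent cones and the planes $\Pi_t$ do not change, and the band continues. Let $t$ be one of the finitely many times at which $\gamma$ changes simplex, and write $T_{\gamma(t)}N=T_0\times U_1\times\dots\times U_m$. The cone over the incoming band gives a flat wedge $Q$ in this cone. It is the product of the line through $\gamma(t)$ and $o$ with a thin planar sector, one side of which is $\gamma^-(t)$.

If the sector is thin enough, then $Q$ consists of horizontal vectors. Indeed, by Lemma \ref{goodcone}(2), at slightly earlier times the tangent cone of $U_i$ is either a radial factor or one dimensional. In the second case it is a line, which is tangent to the projection of $\Pi_t$.

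Also, if the sector is thin enough, the projection of $Q$ to the thick part of $T_0$ lies in one closed chamber. Choose an apartment of $T_0$ containing this chamber and the component of $\gamma^+(t)$. Its product with the projections of $\Pi_t$ to the $U_i$ is a flat of horizontal vectors containing $Q$ and $\Pi_t$. In this flat, $Q$ extends to a three dimensional half-space bounded by $\Pi_t$. This continues the band past $t$ and proves the claim.

In the band, the curve $\theta=\delta\sin(\pi t/L)$ joins the endpoints of $\gamma$. For small $\delta>0$ it has length less than $L$, a contradiction.

\medskip\noindent\textit{Case 3: $\rk F=2$ and $-\id\notin D$.} Then $D$ is finite. We first reduce $\Sigma$ to a graph.

For $y\in\Sigma$, the cone $T_yN$ is either two dimensional or of the form $\R\times U$ with $U$ a radial factor. Indeed, by Lemma \ref{goodcone}(1), two radial factors would give $-\id\in D$, and so would a radial factor together with a thick one dimensional factor. The points of the second kind form a closed set. At such a point $F$ is not even in the $\R$--variable, so the factor $\R$ has a preferred orientation. Let $\lambda(y)\in[0,\pi]$ be the angle between the vector $y$ and this factor, and call $y$ a \textit{pole} if $\lambda(y)\in\{0,\pi\}$.

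If $y$ is of the second kind and not a pole, then so are all nearby points, and $\Sigma$ is near $y$ a piece of a spherical suspension with latitude $\lambda$. The meridians continue until they reach poles. So each component of the set of these points is a spherical suspension with its two poles removed. The suspended complex is connected of positive dimension, and it is a component of the link of either pole. Call such a component a \textit{spindle}. Outside the spindles, $\Sigma$ is a graph.

Let $G\subset\Sigma$ be obtained by replacing each spindle by two meridians through antipodal points of the suspended complex. It has the following properties.
\begin{itemize}
\item $G$ is a connected graph without leaves, and its local geodesics are local geodesics of $\Sigma$. So its cycles have length at least $2\pi$.
\item The valence of $v\in G$ is $\deg v$, and $\varphi$ vanishes outside $G$.
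\item Points at distance at least $\pi$ in $G$ are antipodal in $\Sigma$. To see this, consider a geodesic of $\Sigma$ of length less than $\pi$ with endpoints in $G$. If it stays in one spindle, it lies on the great circle formed by the two meridians. Otherwise it meets spindles only along meridians through its endpoints. In both cases it lies in $G$.
\item If $G$ has diameter at most $\pi$, then so has $\Sigma$. Two points of one spindle are within distance $\pi$. Any two other points lie in some choice of $G$, and all choices are isometric.
\end{itemize}
Along a local geodesic $\gamma$ of $G$, the function in Lemma \ref{transport}(2) is an isometric copy of $F$. If $\gamma$ is a shortest path in $G$ of length $\pi+\epsilon$, then \eqref{ineq} applied to $\gamma(a)$ and $\gamma(\pi+b)$ gives
\begin{equation}\label{arc}
F(re^{i(\pi+b)})\ge F(re^{i(\pi+a)})\qquad\text{for }0\le a\le b\le\epsilon .
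\end{equation}

Suppose that $G$ is a circle, so that $\varphi=0$. If its length exceeded $2\pi$, then \eqref{arc} would make $F$ rotation invariant. So its length is $2\pi$, and we are done.

Otherwise $G$ has branch points. By Lemma \ref{goodcone}(3), each of them corresponds to a mirror of $D$. So $D$ is dihedral of order $2g$, and $g\ge1$ is odd because $-\id\notin D$. The $2g$ mirror rays form two $D$--orbits, which are exchanged by $-\id$. Take the corresponding points as the vertices of $G$. Then $G$ is bipartite, with vertex classes $\mathcal P$ and $\mathcal L$ and edges of length $\pi/g$. From now on we measure distances in $G$ by counting edges, so that cycles have length at least $2g$.

The flux takes a single value $J_{\mathcal P}$ on $\mathcal P$ and the value $-J_{\mathcal P}$ on $\mathcal L$. Since $\sum_{\mathcal P}\deg=\sum_{\mathcal L}\deg$, we get
\begin{equation}\label{sum}
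\sum_v\varphi(v)J(v)=J_{\mathcal P}\Bigl(\sum_{\mathcal P}\deg^2-\sum_{\mathcal L}\deg^2\Bigr).
\end{equation}
Call a vertex class \textit{short} if any two of its vertices are within distance $g-1$. If $\mathcal L$ is not short, then two of its vertices are at distance $g+1$. By \eqref{arc}, $F$ is then nondecreasing along the arc of length $\pi/g$ from a $\mathcal P$--ray to an $\mathcal L$--ray. As $F$ is not rotation invariant, $J_{\mathcal P}<0$. In the same way, if $\mathcal P$ is not short then $J_{\mathcal P}>0$. So one class is short, and we may assume it is $\mathcal P$.

We now compare degrees, as in the theorem of de Bruijn and Erd\H{o}s \cite{dBE}. Let $\ell\in\mathcal L$ and $v\in\mathcal P$ be at distance $g$. Every neighbour of $\ell$ is within $g-1$ of $v$, so every edge at $\ell$ begins a path of length $g$ to $v$. Paths with different first edges have different last edges, since there are no short cycles. Hence $\deg\ell\le\deg v$. If equality holds, then every neighbour of $v$ is within $g-1$ of $\ell$.

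Choose an edge uniformly at random and direct it away from its $\mathcal L$--vertex $\ell$. Continue it to a non-backtracking path of length $g$ by uniform choices, and let $v$ be the last vertex. The last edge is again uniformly distributed. Taking expectations in $\deg\ell\le\deg v$ gives
\[
\sum_{\mathcal L}\deg^2\le\sum_{\mathcal P}\deg^2,
\]
and equality forces $\mathcal L$ to be short.

If $\mathcal L$ is not short, then \eqref{sum} is therefore negative. If both classes are short, the same inequality holds in both directions, so \eqref{sum} is zero. In that case the diameter of $G$ as a metric graph is at most $\pi$, so $o$ is good.
\end{proof}

\section{The slope has no jumps}\label{jumps}
\begin{prop}\label{allgood}
On every open maximal simplex, $s$ is invariant under parallel transport. Every point of $X$ is good.
\end{prop}

\subsection{Parallel transport}
\begin{lem}\label{parallel}
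Let $\rho$ be a maximal simplex, and suppose that the slope is constant along all geodesics in its interior. Then $s$ is invariant under parallel transport there, so it extends to a parallel function $s_\rho$ on the tangent bundle of the closed simplex. If $x\in\rho$ and $u\in T_xX$ points into the closed simplex $\rho$, then $s^\pm(u)=s_\rho(\pm u)$.
\end{lem}

\begin{proof}
Let $c\colon[0,\epsilon]\to\rho$ be a geodesic in the interior, with initial velocity $u$. Choose $\xi\in B$ with $db_\xi(u)=s(u)$. The slope of $b_\xi\circ c$ is nondecreasing and at most $s(u)$, so $b_\xi\circ c$ is affine. Put $V=\nabla b_\xi\circ c$.

Let $c_\delta$ be a variation of $c$ through geodesics, with Jacobi field $Y$. The difference quotient $(b_\xi\circ c_\delta-b_\xi\circ c)/\delta$ is convex for $\delta>0$ and concave for $\delta<0$. So its limit $\langle V,Y\rangle$ is affine. As this holds for all Jacobi fields, $V$ is smooth. Differentiating twice at a zero of $Y$, where $Y'$ is arbitrary, gives $V'=0$.

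Now let $u_\delta$ be a parallel field along a curve, with $u_0=u$, and let $c_\delta$ have initial velocity $u_\delta$. Then $Y'(0)=0$, so $\langle V,Y\rangle$ is constant. Hence
\[
\epsilon\, s(u_\delta)\ge b_\xi(c_\delta(\epsilon))-b_\xi(c_\delta(0))=\epsilon\, s(u)+o(\delta).
\]
This holds at every point of the curve and for both signs of $\delta$. So the continuous function $s(u_\delta)$ is constant.

For $u$ pointing into the interior of $\rho$, the last assertion follows from the one-sided limits in Lemma \ref{monotone}. The general case follows by continuity in $u$.
\end{proof}

By the last assertion, the functions $s_\rho$ agree on the tangent bundles of common faces. We write $s_\sigma$ for the restriction to a face $\sigma$.

Let $x$ lie in the open simplex $\tau$, and put $P=T_x\tau$. For $y\in N_x$ and $p\in P$ put
\[
f^+(y,p)=s^+(p+y),\qquad f^-(y,p)=s^-(-p+y).
\]
These satisfy \eqref{ineq} by Lemma \ref{monotone}. Suppose that Lemma \ref{parallel} applies to all maximal simplices containing $\tau$. Then $f^\pm$ come from the labelling $f_\rho(y,p)=s_\rho(p+y)$ of $N_x$, and $x$ is good exactly when the apex of $N_x$ is good.

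\begin{lem}\label{limit}
Let $\sigma$ be a simplex properly containing $\tau$. Suppose that Lemma \ref{parallel} applies to the maximal simplices containing $\sigma$, and that the interior points of $\sigma$ are good. Then the points of $N_x$ interior to the cell of $\sigma$ are good.
\end{lem}

\begin{proof}
For such a point $y$, the cone $P\times T_yN_x$ is the limit of the cones $T_{x'}X$ as $x'\to x$ within the open simplex $\sigma$. The cell structure is fixed, and the metrics and the functions $s_\rho$ converge. Opposite vectors in the limit are nearly opposite in $T_{x'}X$. Since the spaces of directions are geodesically complete, they are close to opposite vectors of $T_{x'}X$. So the equality $s^+(v)=s^-(w)$ passes to the limit.
\end{proof}

\subsection{Proof of Proposition \ref{allgood}}
We argue by downward induction on $d$. Assume that Lemma \ref{parallel} applies to the maximal simplices of dimension at least $d+2$, and that all points of open simplices of dimension at least $d+1$ are good. This is clear for $d=\dim X-1$. We show that Lemma \ref{parallel} applies to the maximal $(d+1)$--simplices, and that the points of open $d$--simplices are good.

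Fix $x_0\in X$ and put $\chi_R=\max\{0,\min\{1,R+1-d(\cdot,\Gamma x_0)\}\}$. These functions are $\Gamma$--invariant and $1$--Lipschitz, have cocompact support, and increase to $1$. By \eqref{covol}, the sums
\begin{equation}\label{cutoff}
{\sum_{\sigma\text{ maximal}}}'\int_\sigma|\nabla\chi_R|,\qquad{\sum_{\dim\sigma\ge1}}'\varphi(\sigma)\int_\sigma|\nabla\chi_R|
\end{equation}
tend to zero as $R\to\infty$. We will use that a $\Gamma$--invariant quantity attached to pairs $\tau\subset\sigma$ can be summed either as $\sum'_\sigma\sum_\tau$ or as $\sum'_\tau\sum_\sigma$.

Let $x$ lie in an open $d$--simplex $\tau$ which is not maximal. Let $v_1,\dots,v_m$ be the isolated points of $\Sigma_x$, and let $\Sigma'$ be the union of the other components. By Lemma \ref{limit}, the nonzero points of the cone over $\Sigma'$ are good. Every point of $\Sigma'$ is an end of a local geodesic of length $\pi$. So Lemma \ref{transport}(2) shows, for fixed $r$ and $p$, that
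\begin{equation}\label{values}
\text{$f^+(r\,\cdot)$ and $f^-(r\,\cdot)$ have the same range on each component of $\Sigma'$.}
\end{equation}

\medskip\noindent\textit{Step 1: Links with an isolated point.} Suppose that $m\ge1$, and put $a_i=f^+(rv_i)$ and $b_i=f^-(rv_i)$. We claim that
\begin{equation}\label{facet}
\sum_i(a_i-b_i)\ge0,
\end{equation}
and that if equality holds for all $r$ and $p$, then $x$ is good and $f^+=f^-$ on the cone over $\Sigma'$.

If $\Sigma'$ is empty, then $m\ge2$ and $a_i\ge b_j$ for $i\ne j$. The claim follows from $(m-1)\sum_i(a_i-b_i)=\sum_{i\ne j}(a_i-b_j)$. Otherwise, \eqref{ineq} and \eqref{values} give
\[
a_i\ge\max_{\Sigma'}f^\pm(r\,\cdot)\ge\min_{\Sigma'}f^\pm(r\,\cdot)\ge b_j
\]
for all $i,j$, and the claim follows again.

Let $\rho$ be a maximal $(d+1)$--simplex with inward normal $\nu$. Let $\mu$ be the measure $\langle u,\nu\rangle\,du\,dx$ on the inward unit vectors over its facets. Geodesics in $\rho$ are minimizing, so they have bounded length. For almost every $u$, the geodesic $c_u$ crosses the interior of $\rho$ and leaves transversally through a facet. The map from $u$ to the reversed exit vector preserves $\mu$. Integrating $d(\chi_RS_{c_u})$ along $c_u$ and then over $u$, we get from Santal\'o's formula
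\[
\int\chi_R\,(s^--s^+)\,d\mu=\int\Bigl(\int\chi_R\,dS_{c_u}\Bigr)d\mu+O\Bigl(\int_\rho|\nabla\chi_R|\Bigr).
\]

Sum this over $\rho$, and group the terms on the left by facets. At a point $x$ of a facet, the substitution $p\mapsto-p$ in $s^-$ turns the left side into an integral of $-\chi_R(x)\sum_i(a_i-b_i)$. This is nonpositive by \eqref{facet}, while the first term on the right is nonnegative. Both are monotone in $R$, and the error tends to zero by \eqref{cutoff}. So both vanish.

Thus the slope is constant along almost every geodesic in $\rho$, and by continuity along all of them. So Lemma \ref{parallel} applies to $\rho$. Also, equality holds in \eqref{facet} almost everywhere, and hence everywhere by the continuity of the functions $s_\rho$. So $x$ is good when $m\ge1$.

\medskip\noindent\textit{Step 2: The remaining links.} Now $N_x$ is labelled for every $x$ in an open $d$--simplex. Put
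\[
\Phi(x)=\sum_{v\in\Sigma_x}\varphi(v)J(v).
\]
This is continuous on each open $d$--simplex. We claim that $\Phi(x)\le0$, and that $x$ is good if $\Phi(x)=0$.

If $\Sigma_x$ is connected, this is Proposition \ref{flux}. If it has an isolated point, then $x$ is good and $\Phi(x)=0$ by Step 1, since $\varphi$ vanishes at isolated points. If it is disconnected without isolated points, then \eqref{ineq} and \eqref{values} show that $f^+$ and $f^-$ are the same function of the length alone. Again $x$ is good and $\Phi(x)=0$.

It remains to show that $\Phi=0$. Let $\sigma$ be a $(d+1)$--simplex with $\varphi(\sigma)>0$. We first check that $s_\sigma$ is parallel for the Levi-Civita connection of $\sigma$ itself.

Choose a maximal simplex $\rho\supset\sigma$. The interior points of $\sigma$ are good. So by Lemmas \ref{limit} and \ref{goodcone}(3), $s_\rho$ is invariant under the map fixing $T\sigma$ and reversing its normal space. Let $u(t)$ be parallel in $\sigma$ along a curve. Its covariant derivative $a$ in $\rho$ is normal to $\sigma$. The function $s_\rho(u(t))$ is Lipschitz. Where it is differentiable, its derivative equals both $Ds_\rho(u;a)$ and $-Ds_\rho(u;-a)$, where $D$ is the one-sided directional derivative in the fibre. By the symmetry, $Ds_\rho(u;a)=Ds_\rho(u;-a)$. So the derivative is zero.

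It follows that
\[
V_\sigma(x)=\int_{T_x\sigma}s_\sigma(u)\,u\,e^{-|u|^2}\,du
\]
is a parallel vector field on $\sigma$, of length bounded in terms of $d$. Up to a constant it is the Steiner point of the convex body with support function $s_\sigma$. At a point $x$ of a facet of $\sigma$, the inward normal is the vertex $v\in\Sigma_x$ corresponding to $\sigma$. We have $\langle V_\sigma,v\rangle=J(v)$ and $\varphi(v)=\varphi(\sigma)$. The divergence theorem for $\chi_RV_\sigma$ therefore gives
\[
{\sum_{\dim\tau=d}}'\int_\tau\chi_R\,\Phi=-{\sum_{\dim\sigma=d+1}}'\varphi(\sigma)\int_\sigma\langle V_\sigma,\nabla\chi_R\rangle .
\]
The right side tends to zero by \eqref{cutoff}. Since $\Phi\le0$ is continuous, $\Phi=0$. This completes the induction.\qed

\section{Geodesics tangent to faces}\label{tangent}
A geodesic can change simplices infinitely often in finite time, and it can run inside a face which is curved in the adjacent simplices. So Proposition \ref{allgood} does not yet show that the slope is constant.

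\begin{prop}\label{constant}
The slope $S=S_c$ is constant along every geodesic $c$ of $X$.
\end{prop}

\begin{proof}
By Lemma \ref{monotone} and Proposition \ref{allgood}, $S$ is continuous and nondecreasing. We show, by downward induction on $\dim\tau$, that $S$ is constant near each time at which $c$ lies in the open simplex $\tau$. For maximal $\tau$ this is part of Proposition \ref{allgood}.

Restrict $c$ to a short compact interval $I$ around such a time, so that it stays near a point of the open simplex $\tau$. Let $E=\{t\in I:c(t)\in\tau\}$, and let $E'$ be the set of accumulation points of $E$. By induction $S$ is locally constant on $I\setminus E$, and $E\setminus E'$ is countable. So it suffices to show that $S|_{E'}$ is Lipschitz and has nonpositive derivative almost everywhere.

For $t\in E'$, one of the vectors $c^\pm(t)$ is tangent to $\tau$. Since $T\tau$ is a Euclidean factor of the tangent cone, the other is its negative. So $c$ has a velocity $u(t)\in T\tau$, and $S(t)=s_\tau(u(t))$.

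\medskip\noindent\textit{Step 1: The geodesic equation.} Let $V$ be a vector field which is constant in barycentric coordinates and tangent to $\tau$. Near $c(I)$, translation by $\epsilon V$ preserves every simplex. Write $g$ for the metrics of the simplices. For $t_1<t_2$ in $E'$, the translate of $c|_{[t_1,t_2]}$ has length
\[
t_2-t_1+\frac\epsilon2\int_{t_1}^{t_2}(\partial_Vg)(\dot c,\dot c)\,dt+O(\epsilon^2).
\]
This length is at least the difference of the distances of its endpoints from a point on a backward extension of $c$. That difference is
\[
t_2-t_1+\epsilon\bigl(\langle V,u(t_2)\rangle-\langle V,u(t_1)\rangle\bigr)+o(\epsilon).
\]
Using both signs of $\epsilon$, we obtain
\[
\langle V,u(t_2)\rangle-\langle V,u(t_1)\rangle=\frac12\int_{t_1}^{t_2}(\partial_Vg)(\dot c,\dot c)\,dt .
\]
Hence $u\colon E'\to T\tau$ is Lipschitz, and so is $S|_{E'}$. Moreover, at almost every $t\in E'$ the map $u$ satisfies the geodesic equation of the Riemannian manifold $\tau$.

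Fix such a time $t$ which is also a density point of $E'$ and at which $S$ is differentiable. Put $x=c(t)$ and $u=u(t)$. For each maximal simplex $\rho\supset\tau$, let $a_\rho=\mathrm{II}_\rho(u,u)$, where $\mathrm{II}_\rho$ is the second fundamental form of $\tau$ in $\rho$. Since $s_\rho$ is parallel, $S'(t)=Ds_\rho(u;a_\rho)=-Ds_\rho(u;-a_\rho)$. Therefore
\begin{equation}\label{deriv}
S'(t)=\langle\zeta,a_\rho\rangle\qquad\text{for every subgradient $\zeta$ of $s_\rho$ at $u$.}
\end{equation}

\medskip\noindent\textit{Step 2: The face bends away from every simplex.} We claim that
\begin{equation}\label{sign}
\langle w,a_\rho\rangle\le0\qquad\text{for every $w\in N_x$ pointing into $\rho$.}
\end{equation}

A point near $x$ is described by a point $y\in\tau$ and by its barycentric coordinates $n=(n_v)$ at the vertices $v$ of $\Lk\tau$. Let $Z_v(y)$ be the tangential component of $\partial/\partial n_v$ at $y$. It depends only on the simplex spanned by $\tau$ and $v$. Replace $y$ by $q=y+\sum_vn_vZ_v(y)$. In the coordinates $(q,n)$ the vectors $\partial/\partial n_v$ are normal to $\tau$ along $\tau$. So on every simplex near $x$,
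\begin{equation}\label{metric}
|(\dot q,\dot n)|^2\ge(1-C|n|)\,|\dot q|_\tau^2+C^{-1}|\dot n|^2
\end{equation}
for some constant $C$.

Consider a complementary interval of $E$ near $t$, of length $e$, and let $M$ be the maximum of $|n|$ on it. Along this interval, $q$ joins two points whose distance in $\tau$ is at least $e$. Integrating \eqref{metric} gives $e\ge(1-CM)e+4C^{-1}M^2/e$. So $M\le C^2e^2$.

Take $t_1<t<t_2$ in $E$ with $h=t_2-t_1$ small. Since $t$ is a density point, the complementary intervals in $[t_1,t_2]$ have total length $o(h)$. Hence $\int_{t_1}^{t_2}|n|=o(h^3)$. By \eqref{metric}, the distance $\ell$ in $\tau$ between $c(t_1)$ and $c(t_2)$ satisfies
\[
h\le\ell\le h+o(h^3).
\]

Suppose that \eqref{sign} fails. We may take $w$ to be a unit vector pointing into the interior of $\rho$. Let $\alpha\colon[0,\ell]\to\tau$ be the geodesic of $\tau$ from $c(t_1)$ to $c(t_2)$. Its velocity tends to $u$ as $h\to0$. For fixed $\delta>0$, the curve $\alpha(\theta)+\delta\,\theta(\ell-\theta)w$ lies in $\rho$ and has length
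\[
\ell-\tfrac16\bigl(\delta\langle w,a_\rho\rangle-\delta^2\bigr)\ell^3+o(\ell^3).
\]
If $\delta<\langle w,a_\rho\rangle$ and $h$ is small, this is less than $h$. That contradicts the minimality of $c$.

\medskip\noindent\textit{Step 3: Some subgradient points inward.} Write $\zeta^\perp$ for the component of $\zeta$ normal to $\tau$. Let $\kappa$ be the maximum of $|\zeta^\perp|$ over all maximal $\rho\supset\tau$ and all subgradients $\zeta$ of $s_\rho$ at $u$. If $\kappa=0$, then $S'(t)=0$ by \eqref{deriv}.

Otherwise, choose $\rho$ and $\zeta$ attaining the maximum, and put $e=\zeta^\perp/\kappa$. Take a ray in $N_x$ which starts in the interior of the cell of $\rho$ with velocity $e$. Let $w$ be its asymptotic direction. All points of $N_x$ are good, by Proposition \ref{allgood} and Lemma \ref{limit}. So Lemma \ref{transport}(1) gives
\[
s^+(u+\epsilon w)=s_\rho(u+\epsilon e)\ge s_\tau(u)+\epsilon\kappa\qquad\text{for }\epsilon>0 .
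\]
Let $\rho'$ be a maximal simplex into which $w$ points. Then $Ds_{\rho'}(u;w)\ge\kappa$, so some subgradient $\zeta'$ of $s_{\rho'}$ at $u$ has $\langle\zeta',w\rangle\ge\kappa$. By the definition of $\kappa$, this forces $\zeta'^\perp=\kappa w$. Now \eqref{deriv} and \eqref{sign} give $S'(t)=\kappa\langle w,a_{\rho'}\rangle\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{law}]
By Proposition \ref{constant}, the two limits in Lemma \ref{monotone} are equal.
\end{proof}

\section{Duality and its applications}\label{applications}
\subsection{The duality condition}
The set of dual pairs is closed in $\partial X\times\partial X$, and it is invariant under $\Gamma\times\Gamma$. Recurrence produces some dual pairs, and Theorem \ref{law} will produce all the others.

\begin{lem}\label{recurrent}
Every unit vector at an interior point of a top dimensional simplex is tangent to a line whose endpoints are dual.
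\end{lem}

\begin{proof}
Each facet of a top dimensional simplex lies in at least one other such simplex. A geodesic meeting the facet transversally can be continued into any of them. Choose the continuation uniformly at random. As in \cite[Section 3]{BB95}, this gives a measure on the space of lines which is invariant under $\Gamma$ and under the geodesic flow. It projects to the Liouville measure on the unit tangent bundles of the top dimensional simplices.

By \eqref{covol} this measure is finite modulo $\Gamma$. So for almost every line $c$ there are $t_j\to\infty$ and $\gamma_j\in\Gamma$ with $\gamma_jc(t_j+\cdot)\to c$. Then $\gamma_j^{-1}c(0)\to c(+\infty)$ and $\gamma_jc(0)\to c(-\infty)$. This proves the lemma for a dense set of vectors, and the general case follows by taking limits.
\end{proof}

By Theorem \ref{law}, for a line $c$ and a nonempty closed invariant set $B$,
\begin{equation}\label{criterion}
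c(-\infty)\in B\iff S_c\equiv1\iff\sup_{\xi\in B}\angle(\xi,c(+\infty))=\pi .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c$ be a line from $\eta$ to $\xi$. Choose a line $c_1$ ending at $\xi$ with $c_1(0)$ interior to a top dimensional simplex. By Lemma \ref{recurrent}, there is a line $c_2$ with the same velocity at time $0$ whose endpoints $\eta_2=c_2(-\infty)$ and $\xi_2=c_2(+\infty)$ are dual. By Proposition \ref{constant}, $c_1$ and $c_2$ have the same slope for every $B$. So do the two reversed lines.

Take $B=\overline{\Gamma\eta_2}$. Then $c_2$ has slope $1$, and so has $c_1$. The last condition in \eqref{criterion} depends only on the forward endpoint, so $c$ has slope $1$ as well. Thus $\eta\in\overline{\Gamma\eta_2}$.

Next take $B=\overline{\Gamma\xi_2}$. The reverse of $c_2$ has slope $1$, and so has the reverse of $c_1$. Thus $\xi\in\overline{\Gamma\xi_2}$. Hence $\xi$ and $\eta$ are dual.
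\end{proof}

\subsection{The closing lemma}
\begin{proof}[Proof of Theorem \ref{closing}]
Let $c$ be a rank one line, and choose $\gamma_j\in\Gamma$ with $\gamma_j^{\pm1}x\to c(\pm\infty)$. By \cite[Lemmas III.3.1 and III.3.2]{Ba}, for large $j$ the element $\gamma_j$ has an axis of rank one, and the endpoints of these axes converge to those of $c$.

For a proper geodesically complete $CAT(0)$ space satisfying the duality condition, Ontaneda and Ricks \cite{OR} show that there is an integer $k$ with the following properties: every line lies in a $k$--flat, and the parallel set of a generic line is a $k$--flat. If $k=1$, there is a rank one line, so (1) holds. If $k\ge2$, then (2) holds. The two cases clearly exclude each other.
\end{proof}

\begin{proof}[Proof of Corollary \ref{flats}]
Let $c$ be an axis of a rank one element $\gamma$. By \cite{BF} it is contracting: balls disjoint from $c$ have uniformly bounded projections to $c$. Consequently, a segment whose projection is long passes uniformly close to the middle of that projection. This cannot hold for all segments of a wide parallel family. So flats of dimension at least two have uniformly bounded projections to $c$.

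Two adjacent vertices of $\mathcal G_1$ contain pairs of points which are at bounded distance from each other and arbitrarily far from $c$. So their projections are uniformly close. Hence, for a top dimensional flat $F$, the distance from $F$ to $\gamma^jF$ in $\mathcal G_1$ is unbounded. Together with Theorem \ref{closing}, this proves (1).

A contracting line is Morse. Its image under a quasi-isometry $X\to X'$ is therefore at finite Hausdorff distance from a Morse line in $X'$, and a Morse line has rank one. So (2) also follows from Theorem \ref{closing}.
\end{proof}

\subsection{Actions which are not minimal}
\begin{proof}[Proof of Corollary \ref{rigid}]
Since $X$ is not a line, $\partial X$ has more than two points. In that case duality and the existence of a rank one line imply that the action on $\partial X$ is minimal \cite[Section III.3]{Ba}. So $X$ has no rank one line. Hence its Tits boundary has diameter $\pi$, and $\partial X$ is connected.

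For a nonempty closed invariant set $B$, let $B^*$ be the set of forward endpoints of lines starting in $B$. By \eqref{criterion}, \textit{every} line ending in $B^*$ starts in $B$. Considering the lines through one point shows that $B^*$ is closed. It follows that $B\mapsto B^*$ is an inclusion preserving involution. By \eqref{criterion} again, every antipode of a point of $B$ lies in $B^*$, and every antipode of a point of $B^*$ lies in $B$. So $B\cup B^*$ is closed and symmetric.

Take $B$ minimal. Then $B^*$ is minimal too, so the two sets are equal or disjoint. As $\partial X$ is connected and not minimal, $B\cup B^*\ne\partial X$.

The Tits boundary is finite dimensional \cite{Kl}. If it is geodesically complete, then by Theorem \ref{lytchak} it is a join or a connected thick irreducible building. In the first case $X$ is a product \cite[Proposition 2.3.7]{KL}. In the second case $X$ is a symmetric space or a Euclidean building by \cite[Main Theorem]{Le}.
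\end{proof}

\end{document}
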